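\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The phase diagram of the continuum Widom--Rowlinson model in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Widom--Rowlinson (or area-interaction) model is a Gibbs point process in $\R^d$ with an activity $z$ and an inverse temperature $\beta$. Its Gibbs measures are conjectured to be non-unique exactly on a half-line of the diagonal $z=\beta$. Dereudre and Houdebert proved this outside a bounded region, whose size grows with $d$. We prove it, for all large $d$, outside a square whose side is exponentially small in $d$. Precisely, in units where the unit ball has volume one, if $(z,\beta)\notin(e,e+e^{-cd})^2$ then non-uniqueness holds if and only if $z=\beta>e$. In particular the critical activity tends to $e$. We also determine the densities of the liquid and of the gas, and we show that uniqueness holds in every dimension when $\min(z,\beta)\le e$.
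\end{abstract}

\section{Introduction}

The Widom--Rowlinson model \cite{WR} gives a finite configuration $\omega\subset\R^d$ the weight
\[
z^{\#\omega}\exp\Big(-\beta\,\Big|\bigcup_{x\in\omega}B(x)\Big|\Big),
\]
where $B(x)$ is the closed unit ball centred at $x$. We measure volumes so that $|B(x)|=1$. The model is a marginal of a mixture of two colours, with activities $z$ and $\beta$, in which points of different colours are more than $1$ apart. Using the symmetry between the colours, Ruelle \cite{Ru} and Chayes, Chayes and Koteck\'y \cite{CCK} proved that a liquid and a gas coexist when $z=\beta$ is large. The conjecture, stated in \cite{DH} and supported by simulations \cite{Ho}, is that coexistence occurs if and only if $z=\beta$ and this value is above a threshold.

Dereudre and Houdebert \cite{DH} proved that, for $\beta$ larger than some $\tilde\beta(d)$, non-uniqueness holds if and only if $z=\beta$. Their method requires that the unit balls around the gas particles do not percolate. This forces $\tilde\beta(d)\to\infty$, whereas mean-field theory puts the critical point at $z=\beta=e$.

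In this paper we prove the conjecture in high dimension for all parameters outside an exponentially small square with corner $(e,e)$. We do not settle it inside this square, nor in low dimension.

The proof has three steps. First, on the diagonal, we give all large clusters the same colour. This costs little entropy, and a free-energy estimate shows that the recoloured configuration is in a pure phase. Recolouring preserves the number of points, while an interface causes a deficit of points, so interfaces are unlikely. Second, this estimate controls only averages over large balls, and in high dimension such an average misses even a droplet of half the radius. We make it pointwise by applying the FKG inequality to many translates of a bad event. Third, we run disagreement percolation between two independent copies. Its branching number is the product of the liquid and gas densities, which is below $1$ all the way to the mean-field critical point.

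Section~\ref{s:pre} introduces the model and the tools, and Section~\ref{s:res} states the results. Theorem~\ref{t:small} is proved in Section~\ref{s:small}. Theorem~\ref{t:main} is proved in Section~\ref{s:sym} for $z=\beta$ and in Section~\ref{s:asym} for $z\ne\beta$. Three technical lemmas are proved in the Annex.

\section{Preliminaries}\label{s:pre}

\subsection{Space and units}

Volumes $|\cdot|$, integrals and intensities refer to Lebesgue measure divided by the volume $v_d$ of the unit ball. Our $z$ and $\beta$ are therefore $v_d$ times those of \cite{DH}, and the closed ball $B_r(x)$ has volume $r^d$. The letter $C$ denotes absolute constants. Put
\[
Wf(x)=\int_{B(x)}f,\qquad W_2(x)=|B(0)\cap B(x)|,\qquad \eps=2(4/5)^{d/2}.
\]
The operator $W$ is self-adjoint and Markov, and $W^2$ is convolution with $W_2$. If $0\le f\le1$ then $Wf$ is $d$-Lipschitz, since $|B(x)\setminus B(y)|\le d|x-y|$. We have $W_2(x)\le(1-|x|^2/4)_+^{d/2}$. Splitting at $|x|^2=4/5$ gives
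\begin{equation}\label{e:W}
\|WW_2\|_\infty\le\eps,\qquad\text{and hence}\qquad \int W_2^2=(W^2W_2)(0)\le\eps .
\end{equation}

\subsection{Gibbs measures and stochastic domination}

A pair $\omega=(\omega_1,\omega_2)$ of locally finite sets is \emph{allowed} if $|x-y|>1$ for all $x\in\omega_1$, $y\in\omega_2$. A \emph{bicolour Gibbs measure} with activities $z_1,z_2>0$ is a law on allowed pairs with the following property. Given the points outside a bounded set, those inside form two independent Poisson processes of intensities $z_1,z_2$, conditioned on the pair being allowed. The area-interaction measures with parameters $(z,\beta)$ are the laws of $\omega_1$ for $(z_1,z_2)=(z,\beta)$, and this correspondence is a bijection \cite{CCK,DH}. Uniqueness is thus symmetric in $z$ and $\beta$.

We order pairs by adding points of colour $1$ and deleting points of colour $2$, and write $\preceq$ for stochastic domination. Let $V_i$ be the set of points at distance more than $1$ from $\omega_{3-i}$. Let $Q_n=(-n,n]^d$, and let $\mu_n^+$ be the law of independent Poisson processes $\omega_1$ on $Q_n$ and $\omega_2$ on $Q_{n-1}$, conditioned to be allowed. The following facts are standard; see \cite{CCK,GK} and \cite[Section 2]{DH}.

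\begin{proposition}\label{p:std}
\begin{enumerate}
\item Under a Gibbs measure, given $\omega_{3-i}$, the set $\omega_i$ is Poisson with intensity $z_i\1_{V_i}$.
\item There are Gibbs measures $\mu^\pm=\mu^\pm_{z_1,z_2}$ such that $\mu^-\preceq\mu\preceq\mu^+$ for every Gibbs measure $\mu$. They are stationary and tail trivial, increase with $z_1$ and decrease with $z_2$. On local events $\mu_n^+\to\mu^+$. Under $\mu^+$, local events increasing in $\omega_2$ are positively correlated (FKG).
\item For fixed $z_1$, we have $\mu^+=\mu^-$ for all but countably many $z_2$.
\end{enumerate}
\end{proposition}

The laws of $\omega_1$ under $\mu^+$ and $\mu^-$ are the wired (liquid) and free (gas) area-interaction measures. Uniqueness holds as soon as they have the same intensity. Passing through a value $z_2\in(\beta,z)$ with uniqueness, we get
\begin{equation}\label{e:dom}
\mu^+_{z,z}\preceq\mu^-_{z,\beta}\qquad\text{for }\beta<z .
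\end{equation}

\subsection{Local densities}

Define
\[
N_i(y)=\#(\omega_i\cap B(y)),\qquad u_i=z_iW\1_{V_i},\qquad \xi_i=u_i-z_iWe^{-u_{3-i}}.
\]
Given $\omega_{3-i}$, the variable $N_i(y)$ is Poisson with mean $u_i(y)$. Since $V_2=\{N_1=0\}$, the field $\xi_2$ is centred given $\omega_2$, and likewise for $\xi_1$. The next two lemmas are proved in the Annex. The second is a form of Finner's inequality \cite{Fi}.

\begin{lemma}\label{l:noise}
Let $z_1,z_2\le z$, let $a\ge0$ be bounded with bounded support, and let $\theta>0$ satisfy $\theta z\|W^2a\|_\infty\le1$. Under any Gibbs measure, and under $\mu_n^+$ for $n$ large,
\[
\log\E\exp\Big(\theta\int a|\xi_i|\Big)\le\theta\sqrt{z^3\eps}\int a+\theta^2z^3\int(W^2a)^2 .
\]
\end{lemma}

\begin{lemma}\label{l:finner}
Let $\eta$ be a Poisson process of bounded intensity and $U$ a bounded set. For $y\in U$ let $X_y$ be a measurable function of $y$ and $\eta\cap B(y)$, with $|X_y|$ at most a constant times $1+\#(\eta\cap B(y))$. Then
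$\E\exp\big(\frac12\int_U(X_y-\log\E e^{X_y})\,dy\big)\le1$.
\end{lemma}

\section{Results}\label{s:res}

\subsection{Already known results}

Let $z_p$ be the percolation threshold of the Poisson Boolean model of radius $1$. In our units $z_p\sim2^{-d}$ \cite{Pe}. It is shown in \cite{DH} that uniqueness holds below the percolation threshold $z_c(\beta)$ of the area-interaction model itself, and that $z_p\le z_c(\beta)\le z_pe^\beta$. The sharp transition is deduced there from the identity $z_c(\beta)=\beta$ for $\beta>\tilde\beta(d)$. Necessarily $\tilde\beta(d)\ge d\log2$ for large $d$.

General criteria for repulsive pair potentials give uniqueness when both activities are small. The criterion of Michelen and Perkins \cite{MP} covers $\max(z,\beta)<e$, with an improvement by a connective constant; see also Betsch and Last \cite{BL}. For the closest lattice model, the hard-core model on $\Z^d$, Hadas and Peled \cite{HP} recently proved coexistence at fugacities above $C\log d/d$. They conjecture that the threshold is asymptotic to $e/(2d)$. Corollary~\ref{c:main} below contains the continuum analogue of that conjecture.

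\subsection{New results}

\begin{theorem}\label{t:small}
In every dimension, the area-interaction measure is unique if $\min(z,\beta)\le e$.
\end{theorem}

This is a continuum counterpart of the one-sided conditions of Liu and Lu \cite{LL} and Chen, Liu and Yin \cite{CLY} for bipartite graphs. The proof combines their logarithmic change of variable with the recursion of \cite{MP}.

For $z>e$ define $m>0$ and the mean-field densities $\rho_-<1<\rho_+$ by
\begin{equation}\label{e:rho}
z=\frac{m}{\sinh m}\,e^{m\coth m},\qquad \rho_\pm=\frac{m\,e^{\pm m}}{\sinh m}.
\end{equation}
They satisfy $\rho_\pm=ze^{-\rho_\mp}$ and $\rho_+-\rho_-=2m$. Our main result is the following.

\begin{theorem}\label{t:main}
There are absolute constants $c>0$ and $d_0$ such that the following holds for $d\ge d_0$ and $\max(z,\beta)\ge e+e^{-cd}$.
\begin{enumerate}
\item If $z=\beta$, the wired and free area-interaction measures are different. Their intensities are within $ze^{-cd}$ of $\rho_+$ and $\rho_-$ respectively.
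\item If $z\ne\beta$, the area-interaction measure is unique.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:main}
\begin{enumerate}
\item For $d\ge d_0$ and $(z,\beta)\notin(e,e+e^{-cd})^2$, non-uniqueness holds if and only if $z=\beta>e$.
\item There is an absolute constant $C$ such that, for every $d\ge2$ and $\max(z,\beta)\ge C$, non-uniqueness holds if and only if $z=\beta$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first item combines the two theorems. For the second, use \cite[Corollary 3.1]{DH} in the finitely many dimensions $d<d_0$.
\end{proof}

\section{Proof of Theorem \ref{t:small}}\label{s:small}

Assume $z_2\le e$. Let $\lambda=(\lambda_1,\lambda_2)$ be activity functions of bounded support with $0\le\lambda_i\le z_i$. Let $e^{-h_i^\lambda(x)}$ be the probability that $N_i(x)=0$ in the bicolour model with these activities, and let $Z(\lambda)$ be its partition function. Fix $i$ and $x$, and let $\lambda^r$ be $\lambda$ with $\lambda_i$ set to zero on $B_r(x)$. Decomposing according to the point of colour $i$ nearest to $x$ gives
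\[
Z(\lambda)-Z(\lambda^r)=\int_{B_r(x)}\lambda_i(y)\,Z(\lambda^{|y-x|})\exp\big(-h_{3-i}^{\lambda^{|y-x|}}(y)\big)\,dy .
\]
Since $h_i^\lambda(x)=\log Z(\lambda)-\log Z(\lambda^1)$, integrating the logarithmic derivative in $r$ yields
\begin{equation}\label{e:rec}
h_i^\lambda(x)=\int_{B(x)}\lambda_i(y)\exp\big(-h_{3-i}^{\lambda^{|y-x|}}(y)\big)\,dy .
\end{equation}

Let $\Delta_n\le z_2$ be the supremum of $|h_2^\lambda(x)-h_2^{\lambda'}(x)|$ over all $x$ and all $\lambda,\lambda'$ that agree on $B_{2n}(x)$. Suppose that two activity functions agree on $B_{2n+1}(y)$. By \eqref{e:rec}, their values of $h_1(y)$ either both vanish or have ratio in $[e^{-\Delta_n},e^{\Delta_n}]$. A second use of \eqref{e:rec} gives
\[
\Delta_{n+1}\le\varphi(\Delta_n),\qquad \varphi(s)=e\,\sup_{t\in\R}\big(\exp(-e^t)-\exp(-e^{t+s})\big).
\]
The function $e^t\exp(-e^t)$ vanishes at $\pm\infty$ and attains its maximum $1/e$ only at $t=0$. Hence $\varphi$ is continuous and $\varphi(s)<s$ for $s>0$, so $\Delta_n\to0$.

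A boundary condition outside $Q_n$ only sets the activities to zero on parts of $Q_n$ near its boundary. So the intensity $z_1\mu(N_2(0)=0)$ of $\omega_1$ is the same for $\mu=\mu^+$ and $\mu=\mu^-$. \qed

\section{Proofs in the symmetric case}\label{s:sym}

\subsection{Parameters and main estimates}

In this section $z_1=z_2=z$. Let $L$ satisfy $d\le L\le e^{cd}$ and $z\ge e+1/L$. No upper bound on $z$ is assumed. Put
\[
R=\lceil L^{C_1}\rceil,\qquad\kappa=R^{-1/2},\qquad\delta=R^{-40},\qquad K=\delta^4zR^d .
\]
We write $X\lesssim Y$ if $X\le L^CY$, where $C$ does not depend on $C_1$. We first choose $C_1$ large, then $c$ so small that $\eps\le\delta^{10}$ for large $d$, and finally $d_0$ large.

For $u\in[0,z]$ let
\begin{gather*}
g(u)=ze^{-u},\qquad s(u)=u+u\log(z/u),\qquad q(u)=\min_\pm|u-\rho_\pm|,\\
D(u)=\rho_++\rho_--u-g(u),\qquad \Phi^*=\rho_++\rho_-+\rho_+\rho_-=s(\rho_\pm)+g(\rho_\pm).
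\end{gather*}
The function $s$ is increasing and subadditive, and $s(u)\le2\sqrt{zu}$. The next lemma is proved in the Annex.

\begin{lemma}\label{l:mf}
We have $z\lesssim m$, $\rho_+\ge z/e$ and $\rho_+\rho_-\le\exp(-4L^{-2})$; in particular $\rho_-\le e/z$. For $u\in[0,z]$,
\begin{align}
q(u)^2/z&\lesssim\Phi^*-s(u)-g(u),\label{e:well}\\
q(u)&\lesssim D(u)+2(u-\rho_+)_++2z(\rho_--u)_+,\label{e:chord}\\
|g(u)-\rho_-|&\le e\,|u-\rho_+|.\label{e:lip}
\end{align}
\end{lemma}

Call $x\in\R^d$ a \emph{plus} point if $\int_{B_R(x)}|u_1-\rho_+|\le\kappa zR^d$, and a \emph{minus} point if this holds with $\rho_-$ instead. Such points are \emph{pure}, and the others are \emph{impure}. A finite set is \emph{separated} if its points are at least $10R$ apart. It is \emph{thin} if, for every $r$, each ball of radius $r$ contains at most $1+r/R$ of its points.

\begin{proposition}\label{p:impure}
For every separated set $S$,
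\[
\mu^+(\text{all points of $S$ are impure})\le2e^{-K\#S}.
\]
Moreover $\mu^+[u_1(0)+u_2(0)]\ge\rho_++\rho_--\kappa z$.
\end{proposition}

\begin{proposition}\label{p:plus}
For every thin set $J$,
\[
\mu^+(\text{no point of $J$ is plus})\le e^{-K\#J/4000}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}(1)]
Take $L=e^{cd}$. Proposition~\ref{p:plus} with $J=\{0\}$ and stationarity give $\mu^+|u_1(0)-\rho_+|\le2\kappa z$. The wired intensity is $\mu^+[u_1(0)]$. By symmetry the free intensity is that of $\omega_2$ under $\mu^+$, namely $\mu^+[g(u_1(0))]$. By \eqref{e:lip} it is within $2e\kappa z$ of $\rho_-$. The two intensities differ because $z\lesssim m$.
\end{proof}

\subsection{Proof of Proposition \ref{p:impure}}

We compare the model with its mean-field free energy, as is done for Kac potentials \cite{LMP}. Coarse-graining is replaced by a small net, in the spirit of \cite{CD}.

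Let $U_r=\bigcup_{x\in S}B_r(x)$, $R'=(1+1/d)R$ and $R''=(1+2/d)R$. Put $U=U_{R''}$ and $U^+=U_{R''+1}$, so that $|U^+|\le2|U|\le C|U_R|$. We write $O^*(t)$ for a quantity whose absolute value is $\lesssim tz|U|$.

Take $n$ large, and let $\mu$ be the law of a sample of $\mu^+_n$ whose colours are exchanged with probability $1/2$. A \emph{cluster} is a component of the graph joining points of $\omega_1\cup\omega_2$ at distance at most $1$. The components that leave $Q_{n-1}$ count as a single cluster. Under $\mu$, given $\omega_1\cup\omega_2$, the clusters have independent uniform colours. This is the random-cluster representation of \cite{CCK}.

Let $A$ be any event with $\mu(A)\ge e^{-K\#S}$, let $\omega$ have law $\mu(\cdot\,|A)$, and let $\E$ denote its expectation. This law has relative entropy at most $\delta^4z|U|$ with respect to $\mu$. We repeatedly use the entropy inequality: if $\mu[e^{Y_j}]\le1$ for $j=1,\dots,k$, then for every law $\nu$
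\begin{equation}\label{e:ent}
\nu[\max_jY_j]\le H(\nu|\mu)+\log k .
\end{equation}

\paragraph{Step 1: a net.}
There is a deterministic family $\mathcal F$ of functions $U\to[0,z]$, with $\log\#\mathcal F\le\delta^4z|U|$, such that every configuration has some $\hat u\in\mathcal F$ with
\begin{equation}\label{e:net}
\int_U(u_1-\hat u)^2\le\delta^2z^2|U| .
\end{equation}
Indeed, on $U$ the field $u_1$ is the image under $\1_UW$ of a function of $L^2$ norm at most $2z|U|^{1/2}$. By \eqref{e:W}, the fourth powers of the singular values of $\1_UW$ sum to at most $\eps|U|$. So at most $256\eps\delta^{-4}|U|$ of them exceed $\delta/4$. In the span of the corresponding singular vectors, cover the ball of radius $2z|U|^{1/2}$ by balls of radius $\delta z|U|^{1/2}/2$. This takes at most $(9/\delta)^{256\eps\delta^{-4}|U|}$ balls. Truncating their centres to $[0,z]$ gives $\mathcal F$.

Call a random function $\phi:U\to[-1,1]$ \emph{simple} if it lies in a deterministic family of at most $\#\mathcal F$ functions. Functions on $U$ are extended by zero.

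\paragraph{Step 2: recolouring.}
A cluster is \emph{large} if it has at least $\delta^{-2}$ points in $U^+$. Obtain $\omega'$ from $\omega$ by giving all large clusters colour $1$, and $\omega''$ by giving them colour $2$. Primes on $u_i$ and $N_i$ refer to these configurations.

Let $N$ be the number of points in $U^+$. Each colour is conditionally Poisson under $\mu$, so \eqref{e:ent} gives $\E N\le Cz|U|$. The laws of $\omega'$ and $\omega''$ have densities at most $2^{\delta^2N}/\mu(A)$ with respect to $\mu$. Therefore
\begin{equation}\label{e:H}
\text{the laws of $\omega,\omega',\omega''$ have relative entropy at most }C\delta^2z|U| .
\end{equation}

Next, for every simple $\phi\ge0$,
\begin{equation}\label{e:maj}
\E\int\phi\,(N_2'-N_1')\le O^*(\delta).
\end{equation}
To see this, fix $\phi$. Let $Y_\phi$ be the sum of $\pm W\phi(x)$ over the points $x$ of the clusters that are not large, with sign $+$ for colour $2$ and $-$ for colour $1$. The integral in \eqref{e:maj} is at most $Y_\phi$. By independence of the colours, $\mu[\exp(\delta^3Y_\phi-\delta^4N/2)]\le1$. Now apply \eqref{e:ent} to the law of $\omega$, whose entropy is at most $\delta^4z|U|$.

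\paragraph{Step 3: concentration.}
The estimates of this step use only \eqref{e:H}, so they hold for each of $\omega,\omega',\omega''$. For fixed $\phi:U\to[-1,1]$ we have $\int\phi N_i=\sum_{x\in\omega_i}W\phi(x)$. The Poisson Laplace transform gives $\mu[\exp(\delta\int\phi(N_i-u_i))]\le\exp(\delta^2z|U|)$. Hence
\begin{equation}\label{e:lin}
\E\int\phi\,(N_i-u_i)=O^*(\delta)\qquad\text{for simple }\phi .
\end{equation}

Now let $\phi:U\to[0,1]$ be determined by the points of colour $2$. Put $v=(u_1-\delta z)_+$ and $X_y=\delta z\phi(y)\1_{\{N_1(y)=0\}}$. Then
\[
\log\mu[e^{X_y}\,|\,\omega_2]=\log\big(1+(e^{\delta z\phi}-1)e^{-u_1}\big)\le\delta z\phi\min(1,e^{\delta z-u_1})=\delta\phi\,g(v).
\]
Lemma~\ref{l:finner} and \eqref{e:ent} give
\begin{equation}\label{e:vac}
\E\int\phi\,z\1_{V_2}\le\E\int\phi\,g(v)+O^*(\delta).
\end{equation}
Define the excess free energy $\mathcal E=\Phi^*-s(u_1)-z\1_{V_2}$. Since $s(u_1)\le s(v)+2\sqrt\delta z$, the bounds \eqref{e:vac} and \eqref{e:well} give, for the same $\phi$,
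\begin{equation}\label{e:exc}
\E\int\phi\,\mathcal E\ge L^{-C}\,\E\int\phi\,q(u_1)^2/z+O^*(\sqrt\delta).
\end{equation}

\paragraph{Step 4: the excess is bounded by a boundary term.}
Steps 4 and 5 concern only $\omega'$, and we drop the primes. Let
\[
I(u)=u\log(u/\rho_+)-u+\rho_+=\Phi^*-s(u)+\rho_-(u-1-\rho_+).
\]
On $[0,z]$ we have $(u-\rho_+)^2/(2z)\le I(u)\le e(u-\rho_+)^2/z$. Fix $r\in[R',R''-1]$, and put $\Lambda=U_r$ and $\Lambda^\pm=U_{r\pm1}$. We claim that
\begin{equation}\label{e:fe}
\E\int_{\Lambda^+}\mathcal E\le\E\int_{\Lambda^+\setminus\Lambda^-}I(u_1)+O^*(\sqrt\delta).
\end{equation}

Let $\pi$ be the Poisson law of intensity $\rho_+$ on $\Lambda$. Recall that $z=\rho_+e^{\rho_-}$. Under $\mu$, given $\omega_1\setminus\Lambda$, the set $\omega_1\cap\Lambda$ therefore has density $e^G/Z$ with respect to $\pi$. Here $Z=\pi[e^G]$ and
\[
G=\int_{\Lambda^+}\gamma(N_1(y))\,dy,\qquad\gamma(k)=z\1_{\{k=0\}}+\rho_-(k-1-\rho_+).
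\]
For $f\in\mathcal F$ put $\tilde f=f+\delta z$, $\theta=\1_{\Lambda^-}\log(\tilde f/\rho_+)$ and $Y_f=\int_{\Lambda^-}(\theta N_1-\tilde f+\rho_+)$. By Jensen's inequality $\int(e^{W\theta}-1)\le\int(e^\theta-1)$, which says that $\pi[e^{Y_f}]\le1$. Thus $\mu[\exp(Y_f-G+\log Z)]\le1$, and \eqref{e:ent} gives
\begin{equation}\label{e:three}
\E Y_{\hat u}\le\E G-\E\log Z+O^*(\delta^2).
\end{equation}

We estimate the three terms. The function $\theta/\log(1/\delta)$ built from $\hat u$ is simple, and on $\Lambda^-$ we have $\theta u-\tilde f+\rho_+\ge I(u)-(u-\tilde f)^2/\tilde f$. So \eqref{e:lin} and \eqref{e:net} give
\[
\E Y_{\hat u}\ge\E\int_{\Lambda^-}I(u_1)+O^*(\sqrt\delta),\qquad
\E G=\E\int_{\Lambda^+}\big(I(u_1)-\mathcal E\big)+O^*(\delta).
\]
Finally, $\log Z\ge\int_{\Lambda^+}\bar\gamma_y\,dy$, where $\bar\gamma_y=\pi[\gamma(N_1(y))]\ge-2$ depends only on $(\omega_1\setminus\Lambda)\cap B(y)$. Under $\mu(\cdot\,|\omega_2)$, the variable $\bar\gamma_y$ is a conditional expectation of $\gamma(P)$, with $P$ Poisson of some mean $t\le z$. Its second moment is at most $Cz^2$. Its mean is $g(t)+\rho_-(t-1-\rho_+)$, which is non-negative by convexity of $g$. Hence
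\[
\log\mu[e^{-\delta\bar\gamma_y}\,|\,\omega_2]\le\min(2\delta,C\delta^2z^2)\le C\delta^{3/2}z .
\]
Lemma~\ref{l:finner} and \eqref{e:ent} give $\E\log Z\ge O^*(\sqrt\delta)$. Inserting the three estimates in \eqref{e:three} proves \eqref{e:fe}.

\paragraph{Step 5: the recoloured configuration is liquid.}
Put $M(r)=\E\int_{U_r}I(u_1)$ and $\Theta=M(r+1)-M(r-1)+\sqrt\delta z|U|$. Let $\alpha=m^2/(18z)$, so that $z\lesssim\alpha$. Let $\chi$ equal $1$ below $\rho_-+\alpha$, equal $0$ above $\rho_-+2\alpha$, and be linear in between. Set $\phi=\chi(u_1)\1_\Lambda$. Applying \eqref{e:exc} to $\1_{\Lambda^+}$ and to $\1_{\Lambda^+}-\phi$, and using \eqref{e:fe}, we get
\begin{equation}\label{e:two}
\E\int_{\Lambda^+}q(u_1)^2/z\lesssim\Theta,\qquad\E\int\phi\,\mathcal E\lesssim\Theta .
\end{equation}

The components of $\Lambda$ are convex and far apart. Integrating along segments of length at most $1$ gives
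\[
\|\phi-W\phi\|_1\le\int_\Lambda|\nabla\chi(u_1)|+2\int_{\Lambda\setminus\Lambda^-}\chi(u_1).
\]
Since $u_1$ is $dz$-Lipschitz and $q\ge\alpha$ where $\chi'\ne0$, we have $z|\nabla\chi(u_1)|\lesssim q(u_1)^2/z$. Also $z\chi\lesssim I$. Hence $z\,\E\|\phi-W\phi\|_1\lesssim\Theta$.

The function $\chi(\hat u)\1_\Lambda$ is simple, and by \eqref{e:net} its $L^1$ distance to $\phi$ is $\lesssim\delta|U|$. So \eqref{e:maj} and \eqref{e:lin} give $\E\int\phi(u_2-u_1)\le O^*(\delta)$. Since $\int\phi u_2=\int z\1_{V_2}W\phi$, it follows that $\E\int\phi(z\1_{V_2}-u_1)\lesssim\Theta$. Adding the second bound of \eqref{e:two},
\[
\E\int\phi\,\big(\Phi^*-s(u_1)-u_1\big)\lesssim\Theta .
\]
For $u\le\rho_-+2\alpha$ we have $s(u)+u\le s(\rho_-)+\rho_-+3\sqrt{2\alpha z}=\Phi^*-m$. Therefore $z\,\E\int\phi\lesssim\Theta$.

As $I\lesssim q^2/z+z\chi$, we conclude that $M(r-1)\le L^C\Theta$. We now use Widman's hole-filling trick. The last inequality implies
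\[
M(r-1)\le\frac{L^C}{L^C+1}M(r+1)+\sqrt\delta z|U| .
\]
Iterating $\lfloor R/(3d)\rfloor$ times from $M(R'')\le ez|U|$ gives $M(R'+1)=O^*(\sqrt\delta)$. The same argument applies to $\omega''$ with the colours exchanged. Restoring the primes and using Cauchy--Schwarz,
\begin{equation}\label{e:liq}
\E\int_{U_{R'+1}}\big(|u_1'-\rho_+|+|u_2''-\rho_+|\big)=O^*(\delta^{1/4}).
\end{equation}

\paragraph{Step 6: the original configuration has no interface.}
We have $u_1\le u_1'$ and $u_2\le u_2''$. So \eqref{e:liq} bounds the integrals of $(u_1-\rho_+)_+$ and $(u_2-\rho_+)_+$. We also need the lower bounds
\begin{equation}\label{e:low}
z\,\E\int_{U_{R'}}\big((\rho_--u_1)_++(\rho_--u_2')_+\big)=O^*(R^{-2}).
\end{equation}
If $z\ge R^2$, they follow from $\rho_-\le e/z$. If $z\le R^2$, note that in any configuration convexity of $g$ gives
\[
u_i=Wg(u_{3-i})+\xi_i\ge\rho_--W(u_{3-i}-\rho_+)_+-|\xi_i| .
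\]
Lemma~\ref{l:noise} with $a=\1_U$ and $\theta=\delta$, together with \eqref{e:H}, gives $\E\int_U|\xi_i|\le C\delta z^3|U|$ for both $\omega$ and $\omega'$. With \eqref{e:liq}, this proves \eqref{e:low}.

Choose $w$ with $\1_{U_R}\le w\le\1_{U_{R'}}$ whose Hessian has norm at most $Cd^2R^{-2}$. Then $\|w-Ww\|_1\lesssim R^{-2}|U|$. Recolouring does not change $N_1+N_2$. So \eqref{e:lin}, \eqref{e:liq} and \eqref{e:low} give
\begin{equation}\label{e:count}
\E\int w(u_1+u_2)=\E\int w(u_1'+u_2')+O^*(\delta)\ge(\rho_++\rho_-)\int w+O^*(R^{-2}).
\end{equation}
On the other hand $\int wu_2=\int z\1_{V_2}Ww$, so \eqref{e:vac} gives $\E\int wu_2\le\E\int wg(v)+O^*(R^{-2})$. Together, $\E\int wD(v)\le O^*(R^{-2})$. Apply \eqref{e:chord} to $v$, noting that $(\rho_--v)_+-(\rho_--u_1)_+\le\min(\rho_-,\delta z)\le\sqrt{e\delta}$. We obtain
\begin{equation}\label{e:q}
\E\int_{U_R}q(u_1)=O^*(R^{-2}).
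\end{equation}

We use the following isoperimetric inequality \cite{LS}. If a convex body of diameter $\ell$ is partitioned into $E_-,E_0,E_+$, then $|E_0|\ge\ell^{-1}\operatorname{dist}(E_-,E_+)\min(|E_-|,|E_+|)$. In $B_R(x)$ take $E_-=\{u_1\le\rho_-+m/2\}$ and $E_+=\{u_1\ge\rho_+-m/2\}$. These sets are at least $m/(dz)$ apart, and $q(u_1)\ge m/2$ on $E_0$. Hence
\[
\min_\pm\int_{B_R(x)}|u_1-\rho_\pm|\lesssim R\int_{B_R(x)}q(u_1).
\]
If $A$ were the event that all points of $S$ are impure, this and \eqref{e:q} would give $\kappa\lesssim R^{-1}$, which is false for large $C_1$. So that event has $\mu$-probability below $e^{-K\#S}$. The first claim follows from $\mu_n^+\le2\mu$ by letting $n\to\infty$.

For the second claim use \eqref{e:count} with $S=\{0\}$ and $A$ the sure event. The mean of $u_1+u_2$ is the same under $\mu$ and $\mu_n^+$. Let $n\to\infty$ and use stationarity. \qed

\subsection{Proof of Proposition \ref{p:plus}}

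Fix $x$ and consider the planar lattice $x+\Z^2\times\{0\}$. Since $u_1\in[0,z]$, its average over $B_R(y)$ is $(dz/R)$-Lipschitz in $y$. So adjacent pure sites have the same sign.

For $k\ge1$ consider the rectangle $x+R\big([2^{k-1},2^{k+2}]\times[2^k,2^{k+1}]\big)$, with the coordinates exchanged when $k$ is odd. Lengthwise crossings of consecutive rectangles intersect. Let $\mathcal B_k(x)$ be the event that the $k$th rectangle has no lengthwise crossing by pure sites. Let $\mathcal B_0(x)$ be the event that $x+[0,8R]^2$ contains an impure site.

On $\mathcal B_k(x)$, $k\ge1$, a path of impure sites, with diagonal steps allowed, crosses the rectangle in the short direction. Select its first site, and then repeatedly the site following the last visit to the ball of radius $10R$ around the latest selected site. This gives a separated set of $\lceil2^k/12\rceil$ impure sites within distance $r_k=2^{k+4}R$ of $x$. There are at most $R^{C2^k}$ possibilities for this set. The same holds trivially for $k=0$. Since $K\ge R^{d-160}$, Proposition~\ref{p:impure} gives
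\begin{equation}\label{e:peierls}
\mu^+\Big(\bigcap_j\mathcal B_{k_j}(x_j)\Big)\le\prod_je^{-K2^{k_j}/20}
\end{equation}
whenever the balls $B_{2r_{k_j}}(x_j)$ are disjoint.

By Borel--Cantelli, all large rectangles have pure crossings, and these share a sign $\sigma$. By tail triviality and stationarity, $\sigma$ is deterministic and independent of $x$. If no $\mathcal B_k(x)$ occurs, then $x$ is pure of sign $\sigma$. Thus $\mu^+|u_1(0)-\rho_\sigma|\le2\kappa z$. But $\mu^+[u_2(0)]=\mu^-[u_1(0)]\le\mu^+[u_1(0)]$, so the second claim of Proposition~\ref{p:impure} forces $\sigma=+$.

If no point of $J$ is plus, then some $\mathcal B_{k(x)}(x)$ occurs for each $x\in J$. By Vitali's lemma there is $J'\subset J$ such that the balls $B_{2r_{k(x)}}(x)$, $x\in J'$, are disjoint and their triples cover $J$. As $J$ is thin, $\#J\le97\sum_{x\in J'}2^{k(x)}$. Summing \eqref{e:peierls} over $J'$ and $k(\cdot)$ bounds the probability by
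\[
e^{-K\#J/(40\cdot97)}\Big(1+\sum_{k\ge0}e^{-K2^k/40}\Big)^{\#J}\le e^{-K\#J/4000}.
\]
This proves the proposition. \qed

\section{Proof of uniqueness off the diagonal}\label{s:asym}

We prove Theorem~\ref{t:main}(2). By symmetry assume $z_1=z>z_2=\beta$, so that $z\ge e+e^{-cd}$. The quantities $\rho_\pm,R,\kappa,\delta,K$ are defined from $z$ and $L$ as in Section~\ref{s:sym}. We choose $L$ later.

\subsection{Disagreement percolation}

Under $\P$, let $\omega^+$ and $\omega^-$ be independent with laws $\mu^+_{z,\beta}$ and $\mu^-_{z,\beta}$. Superscripts $\pm$ refer to these copies. Let $\mathcal H$ be the graph joining $x\in\omega_1^+$ to $y\in\omega_2^-$ when $|x-y|\le1$. The next lemma is the argument of van den Berg and Steif \cite{BS}.

\begin{lemma}\label{l:dis}
If $\mathcal H$ has almost surely no infinite component, then the Gibbs measure is unique.
\end{lemma}

\begin{proof}
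Superpose the copies and join points of different colours at distance at most $1$. Every edge joins the two copies, so the component of a point of $\omega_1^+$ is its component in $\mathcal H$. Move every point whose component lies in $Q_n$ to the other copy. Given everything outside $Q_n$, this involution preserves the four independent Poisson laws and the property of being allowed. Hence it preserves $\P$. So the mean number of points of $\omega_1^+\cap B(0)$ whose component lies in $Q_n$ is at most the intensity of $\omega_1^-$. Letting $n\to\infty$ shows that the two intensities agree.
\end{proof}

Call a family of events $(E_y)_{y\in\R^d}$ \emph{rare} if $\P(\bigcap_{y\in J}E_y)\le e^{-L^3\#J}$ for every thin separated set $J$. Fix a maximal set $\mathcal N\subset\R^d$ with mutual distances at least $\delta^2$. A ball of radius $4R$ contains at most $(9R\delta^{-2})^d\le e^{L^2}$ of its points. The next lemma uses the tree embedding of R\'ath \cite{Ra}.

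\begin{lemma}\label{l:tree}
Suppose that there are at most six rare families with the following property. Whenever $B_{R+1}(x)$ contains a point of $\omega_2^-$ in an infinite component of $\mathcal H$, one of their events occurs at some $y\in\{x\}\cup(\mathcal N\cap B_{4R}(x))$. Then $\mathcal H$ has almost surely no infinite component.
\end{lemma}

\begin{proof}
By stationarity it suffices to exclude an infinite component meeting $B(0)$. Let $\Gamma$ be the union of its edges, drawn as segments. Let $\ell_k=100^kR$, and let $\mathcal L_k\ni0$ be a maximal set with mutual distances at least $\ell_k$.

We build a binary tree of depth $n$, with root $0\in\mathcal L_n$, whose nodes of level $k$ are points of $\mathcal L_k$ within $\ell_k$ of $\Gamma$. Given such a node with $k\ge1$, the set $\Gamma$ meets the spheres of radii $\ell_k$ and $2\ell_k$ around it. Choose a point of $\Gamma$ on each sphere, and take as children points of $\mathcal L_{k-1}$ within $\ell_{k-1}$ of them. Each child has at most $403^d$ possible positions, so there are at most $e^{12d2^n}$ trees.

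Two leaves whose last common ancestor has level $k$ are at least $0.9\ell_k$ apart. After moving each leaf by at most $4R$, they are still $0.8\ell_k$ apart. A ball of radius less than $0.4\ell_{k+1}$ then contains at most $2^k$ of the moved leaves, so these form a thin separated set. Each leaf yields one of the rare events, and at least a sixth of these come from one family. The probability is therefore at most
$\big(6e^{12d}(1+e^{L^2})e^{-L^3/6}\big)^{2^n}$, which tends to $0$.
\end{proof}

\subsection{From averages to local estimates}

We spread a local event over a large ball, as in a chessboard estimate, with FKG in the role of reflection positivity. Let $F=(\rho_+-u_1)_+/z$.

\begin{lemma}\label{l:fkg}
The family $\{W^2F^-(y)>\kappa^{1/3}\}$ is rare. If $z\ge\delta^{-5}$, the family $\{u_1^-(y)\le z/2\}$ is rare too.
\end{lemma}

\begin{proof}
These events $E_y$ depend only on colour $2$ and increase with it. By \eqref{e:dom} it suffices to bound their probabilities under $\mu^+=\mu^+_{z,z}$.

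Let $\psi=W_2$ and $p=\lceil\eps R^d\rceil$ for the first family, and $\psi=\1_{B(0)}$ and $p=R^d$ for the second. Take $y_1,\dots,y_p$ independent and uniform in $B_{R-2}(0)$, and put $\phi=\frac1p\sum_j\psi(\cdot-y_j)$. The mean of $\|\phi\|_2^2$ is at most $\|\psi\|_2^2/p+(R-2)^{-d}\le3R^{-d}$. Fix points for which $\|\phi\|_2^2\le3R^{-d}$.

Suppose that $x$ is a plus point. In the first case Cauchy--Schwarz gives
\[
\frac1p\sum_jW^2F(x+y_j)=\int\phi(\cdot-x)F\le\sqrt{3\kappa}<\kappa^{1/3}.
\]
In the second case $|B_{R-1}(x)\setminus V_1|\le\int_{B_R(x)}(1-u_1/z)\le(\kappa+e/z)R^d$, and so
\[
\frac1p\sum_j\Big(1-\frac{u_1(x+y_j)}z\Big)=\int\phi(\cdot-x)\1_{V_1^c}\le\sqrt{3(\kappa+e/z)}<\frac12 .
\]
In both cases some $E_{x+y_j}$ fails. By stationarity, FKG and Proposition~\ref{p:plus},
\[
\mu^+\Big(\bigcap_{x\in J}E_x\Big)^p\le\mu^+\Big(\bigcap_{j\le p}\,\bigcap_{x\in J}E_{x+y_j}\Big)\le e^{-K\#J/4000}.
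\]
In both cases $K/p\ge1/(2\delta)\ge4000L^3$.
\end{proof}

\subsection{End of the proof}

Let $z_*=\lceil d^{C_1}\rceil^{200}$, which is the value of $\delta^{-5}$ for $L=d$.

\paragraph{The case $z\ge z_*$.}
Take $L=d$. Every point of $\omega_2^-$ is within $\delta^2$ of some $y\in\mathcal N$, and then $u_1^-(y)\le dz\delta^2\le z/2$. Lemmas~\ref{l:fkg}, \ref{l:tree} and \ref{l:dis} give uniqueness.

\paragraph{The case $z\le z_*$.}
Take $L=e^{cd}$, so that $z\le L$. The four families $\{W|\xi_i^\pm|(y)>\delta/2\}$ are rare. Indeed, let $J$ be separated and $a=\sum_{y\in J}\1_{B(y)}$. By \eqref{e:W}, $W^2a\le\eps$ and $\int(W^2a)^2\le\eps\#J$. Lemma~\ref{l:noise} with $\theta=(z^3\eps)^{-1/2}$ bounds the probability of the intersection by $\exp((2-\theta\delta/2)\#J)\le e^{-L^3\#J}$.

Suppose that none of these events, and none from the first family of Lemma~\ref{l:fkg}, occurs on $\mathcal N\cap B_{4R}(x)$. By Lipschitz continuity, $W|\xi_i^\pm|\le\delta$ and $W^2F^-\le2\kappa^{1/3}$ on $B_{3R}(x)$. In each copy put $\bar u_i=u_i-\xi_i=z_iWe^{-u_{3-i}}$. Then
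\begin{equation}\label{e:near}
|\bar u_i-z_iWe^{-\bar u_{3-i}}|\le z\delta\qquad\text{on }B_{3R}(x).
\end{equation}
On this ball, \eqref{e:lip} and the monotonicity of $g$ give $W\bar u_2^-\le W^2g(u_1^-)\le\rho_-+6z\kappa^{1/3}$. With $\tau=L^{-2}$, Jensen's inequality and \eqref{e:near} then give $\bar u_1^-\ge\rho_+-\tau$. Trivially $\bar u_1^+\le z$.

We improve these two bounds by iterating $T(u)=z\exp(-\beta e^{-u})$. For $u\ge\rho_+-\tau$, the number $t=\beta e^{-u}$ is at most $\rho_-e^\tau<1$. Hence
\[
0\le T'(u)=zte^{-t}\le\rho_+\rho_-e^\tau\le e^{-3\tau}.
\]
Also $T(\rho_+)\ge\rho_+$. So $T$ has a fixed point $a_0\ge\rho_+$, and $b_0=\beta e^{-a_0}$ satisfies $a_0b_0=T'(a_0)\le e^{-3\tau}$. The maps $T\pm2z^2\delta$ preserve $[\rho_+-\tau,\infty)$.

By \eqref{e:near}, a bound $\bar u_1\ge u$ on $B_r(x)$, $r\le3R$, implies $\bar u_1\ge T(u)-2z^2\delta$ on $B_{r-2}(x)$. Likewise $\bar u_1\le u$ implies $\bar u_1\le T(u)+2z^2\delta$. After $n=\lfloor R/4\rfloor$ iterations both bounds are within $ze^{-3\tau n}+2z^2\delta/\tau$ of $a_0$. Thus, on $B_{2R}(x)$,
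\[
\bar u_1^+\le a_1:=a_0+\sqrt\delta,\qquad\bar u_2^-\le b_1:=b_0+\sqrt\delta .
\]
Put $\eta_1=(u_1^+-a_1)_+$ and $\eta_2=(u_2^--b_1)_+$. Using \eqref{e:near} on the slightly larger ball $B_{2R+1}(x)$, where the same two bounds hold, we see that the event
\[
\mathcal G_x=\{W\eta_1\le\delta\text{ and }W\eta_2\le\delta\text{ on }B_{2R}(x)\}
\]
occurs. This event depends only on $(\omega_2^+,\omega_1^-)$.

Let $E_x$ be the event that $\mathcal G_x$ occurs and that $\mathcal H$ has a self-avoiding path of $2n$ steps starting in $\omega_2^-\cap B_{R+1}(x)$. By Lemmas~\ref{l:tree} and \ref{l:dis}, it remains to show that this sixth family is rare.

Condition on $(\omega_2^+,\omega_1^-)$. Then $\omega_1^+$ and $\omega_2^-$ are independent Poisson processes, so the events $E_x$ at separated points are independent. Let $\lambda_1,\lambda_2\le z$ be their intensities restricted to $B_{2R}(x)$. Put $\mathcal W_if=W(\lambda_if)$ and $h=1+\eta_1/a_1$, so that $1\le h\le1+z$ and $u_1^+\le a_1h$. On $\mathcal G_x$ we have, throughout $B_{2R}(x)$,
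\[
\mathcal W_2h\le b_1+\eta_2+z\delta/a_1,\qquad
\mathcal W_1\mathcal W_2h\le(a_1b_1+2z\delta)h\le e^{-2\tau}h .
\]
By the Mecke formula, the expected number of paths is at most
\[
\int_{B_{R+1}(x)}\lambda_2\,(\mathcal W_1\mathcal W_2)^nh\le z(1+z)(R+1)^de^{-2\tau n}\le e^{-L^3}.
\]
So the family is rare, and Theorem~\ref{t:main} is proved. \qed

\section{Annex}

\subsection{Proof of Lemma \ref{l:noise}}

Take $i=2$ and condition on $\omega_2$. Then $\omega_1$ is Poisson with intensity $\lambda\le z$. Adding a point $x$ to it changes $\xi_2(y)$ by at most $zW_2(x-y)$. The Poisson Poincar\'e inequality and \eqref{e:W} give $\E\xi_2(y)^2\le z^3\eps$. So $Y=\int a|\xi_2|$ has mean at most $\sqrt{z^3\eps}\int a$, and its increment on adding $x$ satisfies $|D_xY|\le zW^2a(x)$.

Wu's inequality \cite{Wu} states that
\[
\operatorname{Ent}(e^{tY})\le\E\Big[e^{tY}\int\Psi(tD_xY)\lambda(x)\,dx\Big],\qquad\Psi(s)=se^s-e^s+1 .
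\]
Since $\Psi(s)\le s^2$ on $[-1,1]$, for $0<t\le\theta$ the derivative of $t^{-1}\log\E e^{tY}$ is at most $z^3\int(W^2a)^2$. Integrating over $(0,\theta]$ proves the lemma. \qed

\subsection{Proof of Lemma \ref{l:finner}}

Partition $\R^d$ into cubes so small that, for each cube $Q$, the set $U_Q$ of $y\in U$ with $B(y)\cap Q\ne\emptyset$ has volume at most $2$. Let $\E_Q$ integrate over $\eta\cap Q$. H\"older's inequality gives
\[
\E_Q\exp\Big(\frac12\int_{U_Q}X_y\,dy\Big)\le\exp\Big(\frac12\int_{U_Q}\log\E_Qe^{X_y}\,dy\Big).
\]
The other $X_y$ do not depend on $\eta\cap Q$. The variable $\log\E_Qe^{X_y}$ still depends only on $\eta\cap B(y)$. Repeat this for each of the finitely many relevant cubes. \qed

\subsection{Proof of Lemma \ref{l:mf}}

Let $\Phi=s+g$. The function $u\Phi''(u)=zue^{-u}-1$ has at most two zeros, so $\Phi$ has at most three critical points. The right side of the first equation in \eqref{e:rho} is continuous in $m$, with limits $e$ at $0$ and $\infty$ at $\infty$. Any solution $m$ gives two critical points $\rho_\pm$ with $\Phi''(\rho_\pm)=(\rho_+\rho_--1)/\rho_\pm<0$, because $\rho_+\rho_-=(m/\sinh m)^2$. Hence $m$ is unique and depends continuously on $z$, and $\Phi$ attains its maximum $\Phi^*$ exactly at $\rho_\pm$.

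We have $\rho_+=ze^{-\rho_-}\ge z/e$, so $2m\ge z/e-1$. Also $\log z=1+m^2/6+O(m^4)$ as $m\to0$. Hence $m\ge z/(C\sqrt L)$, and the first assertions follow.

For \eqref{e:well}, first let $z\in[e,z_0]$, where $z_0$ is a large absolute constant and $\rho_\pm=1$ at $z=e$. The quotient
\[
\frac{\Phi^*-\Phi(u)}{(u-\rho_-)^2(u-\rho_+)^2}
\]
is a fourth divided difference of $-\Phi$, so it extends continuously in $(u,z)$. It is positive everywhere, with value $1/24$ at $(1,e)$. By compactness $\Phi^*-\Phi\ge m^2q^2/C$.

Now let $z\ge z_0$. On $(0,1/(2z)]$, which contains $\rho_-$, we have $\Phi''\le-1$. On $[1/(2z),1]$ we have $\Phi'\le-1$. So $\Phi^*-\Phi\ge(u-\rho_-)^2/2$ on $[0,1]$. On $[3\log z,z]$ we have $\Phi''\le-1/(2z)$, so $\Phi^*-\Phi\ge(u-\rho_+)^2/(4z)$. Between these intervals $\Phi$ has no local maximum, so $\Phi^*-\Phi\ge1/4\ge q^2/z$ there.

The function $D$ is concave, vanishes at $\rho_\pm$, and equals $m\tanh(m/2)$ at their midpoint. So $D\ge\tanh(m/2)\,q$ on $[\rho_-,\rho_+]$. Also $D\ge-(u-\rho_+)$ above $\rho_+$, and $D\ge-z(\rho_--u)$ below $\rho_-$. This gives \eqref{e:chord}. Finally, by convexity the steepest chord of $g$ through $\rho_+$ is the one from $0$. Its slope is at most $z/\rho_+\le e$ in absolute value, which gives \eqref{e:lip}. \qed

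\end{document}
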